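\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\restrict}{\mathord{\upharpoonright}}
\newcommand{\forces}{\Vdash}

\begin{document}
\title{Class forcing can create $0^\#$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that $0^\#$ can be added by tame class forcing. If $0^\#$
exists and $\gamma$ is inaccessible, then $V_\gamma$ is a tame class
generic extension of a model $\la M,\in,A\ra$ in which $0^\#$ does not
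exist. The model $M$ is a cofinality preserving extension of
$L_\gamma$, and it can be chosen to omit any given nonconstructible
set. Thus $\omega_1$-iterable, Ramsey, measurable and stronger
cardinals can be created by class forcing over a model which has no
inner model with any of them.

If $0^{\#\#}$ exists, in particular if there is an $\omega_1$-iterable
cardinal, then $L[0^\#]$ is a tame class generic extension of a proper
inner model. Under this hypothesis we obtain a positive answer to a
question of S.~Friedman.
\end{abstract}
\maketitle

\section{Introduction}
The existence of $0^\#$ divides the large cardinal notions into those
that can hold in $L$ and those that cannot. Gitman and Welch \cite{GW}
located this division inside a single hierarchy. A cardinal $\kappa$ is
\emph{$\alpha$-iterable} if each of its subsets lies in a transitive
model of ${\rm ZFC}^-$ of size $\kappa$ that carries an ultrafilter on
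$\kappa$ with $\alpha$ well-founded iterated ultrapowers. They proved
that for $\alpha<\omega_1^L$ such a cardinal keeps its property in $L$,
whereas an $\omega_1$-iterable cardinal yields $0^\#$. In the same
paper they used a method of Kunen \cite{Kunen} to obtain a cardinal
that is not weakly compact but becomes strongly Ramsey in a forcing
extension. So forcing can create large cardinals. But set forcing never
carries a model across the division, because it cannot add $0^\#$.

It is natural to ask whether class forcing can do so. The appropriate
class forcings are the \emph{tame} ones, which have a definable forcing
relation and preserve ZFC. As usual, the ground model is a structure
$\la M,\in,A\ra$, and the predicate $A$ may be used to define the
forcing. By Jensen's coding theorem \cite{BJW}, tame forcing over $L$
can add a real that is not set generic. Nevertheless, $0^\#$ is not
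generic over any ground model $\la L,\in,A\ra$ (see \cite{Fr00}). In
such an extension, the indiscernibles would provide a truth definition
for $\la L,\in,A\ra$. The forcing theorem would turn it into a truth
definition for the extension itself, contrary to Tarski's theorem.

Two earlier results come close to the question from different sides.
Stanley \cite{Stanley} showed that outer models of sufficiently
non-minimal models are generic extensions, if one does not require the
forcing relation to be definable. Friedman \cite{Fr12} showed that $V$
is always a tame generic extension of its \emph{stable core}. The
stable core, however, contains $0^\#$ whenever it exists (see
\cite{FGM}). Friedman asked whether $0^\#$ is generic over some proper
inner model of $L[0^\#]$; see the open problems in \cite{Fr00} and
\cite{Fr10}. To our knowledge, it has not been known whether tame
forcing can add $0^\#$ to any model at all.

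We show that it can, and that the extension can be prescribed. Suppose
that $0^\#$ exists and $\gamma$ is inaccessible. We prove in Theorem
\ref{th:main} that \emph{$V_\gamma$ is a tame generic extension of a
ground model $\la M,\in,A\ra$ in which $0^\#$ does not exist}. The
model $M$ is obtained from $L_\gamma$ by the Easton support iteration
that adds a Cohen subset to every inaccessible cardinal. Whatever large
cardinals $V_\gamma$ has are therefore created by a single class
forcing over a model that has the cardinals and cofinalities of $L$.
Moreover, the only sets common to all ground models of $V_\gamma$ are
the constructible ones.

The forcing consists of infinitary propositional sentences modulo a
theory, as in Bukovsk\'y's theorem \cite{Buk}, Woodin's extender
algebra and \cite{Fr12}. The new idea is to make that theory the
visible part of a generic theory over $L$ whose axioms are too large to
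belong to $M$. These hidden axioms are strong enough to make $V_\gamma$
generic. The argument from Tarski's theorem does not apply, because
they are not a class of the ground model. The main technical point is
that a formula of given complexity detects only a bounded amount of
information about them. The lemma expressing this is modelled on
Steel's retagging lemma \cite{Steel}. The plan of adding an object
generically, together with a distinguished path through it, comes from
\cite{Kunen}.

In Section \ref{sec:generics}, we use the Silver indiscernibles to
build generic filters over $L$. In Section \ref{sec:theory}, we define
the forcing that adds the theory and prove its key property. In Section
\ref{sec:main}, we prove the main theorem and derive its consequences,
including the one for $L[0^\#]$.

\section{Preliminaries}\label{sec:prelim}
In this section, we fix our conventions on class forcing, infinitary
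sentences and Easton iterations. Throughout the paper, $\gamma$ is an
inaccessible cardinal.

A \emph{ground model} is a structure $\la M,\in,A\ra$, where $M$ is
transitive, $A$ is a finite list of subsets of $M$, and ZFC holds with
its schemes extended to $A$. A \emph{class forcing} is a preorder $\B$
definable over this structure. A filter $K\subseteq\B$ is
\emph{generic} if it meets every dense subclass of $\B$ that is
definable with parameters. The extension $M[K]$ consists of the values
of the names in $M$. The forcing language has predicates for $M$, $A$
and $K$.

\begin{definition}
A class forcing \emph{satisfies the forcing theorem} if the forcing
relation for each formula is definable over the ground model and
satisfies the truth lemma. It is \emph{tame} if, in addition, every
condition forces every axiom of ZFC in the forcing language.
\end{definition}

See \cite{Fr00} for the combinatorial characterization of tameness.

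\begin{definition}
A transitive set $M$ is a \emph{class ground} of $V_\gamma$ if there
are a ground model $\la M,\in,A\ra$, a tame class forcing over it, and
a generic filter $K\in V$ with $M[K]=V_\gamma$.
\end{definition}

A \emph{code} is a sentence built from the propositional variables
$x_\xi$ and $h_\xi$, for $\xi<\gamma$, by negation and conjunctions of
arbitrary sets. Its \emph{size} is the cardinality of its transitive
closure. A pair $(X,H)$ of subsets of $\gamma$ makes $x_\xi$ true when
$\xi\in X$ and makes $h_\xi$ true when $\xi\in H$. We write
$(X,H)\models\theta$ if the code $\theta$ is true under this
assignment.

For $\alpha<\gamma$, an \emph{$\alpha$-code} is a code in which $h_\xi$
occurs only for $\xi<\alpha$. There is no restriction on the variables
$x_\xi$. We let $\theta\restrict\alpha$ be the $\alpha$-code obtained
from $\theta$ by replacing each $h_\xi$ with $\xi\geq\alpha$ by a false
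sentence. Thus
\[
(X,H)\models\theta\restrict\alpha\quad\text{if and only if}\quad
(X,H\cap\alpha)\models\theta.
\]

We need two standard facts about codes. The first is proved by
translating the ramified language for relative constructibility into
codes. The second is an instance of $\Sigma^1_1$-absoluteness.

\begin{fact}\label{f:codes}
Suppose $N$ is a transitive model of {\rm ZFC}.
\begin{itemize}
\item[(1)] Let $a\in N$ be transitive with $L_\gamma\subseteq a$, and
let $\eta$ be the least primitive recursively closed ordinal above the
rank of $a$. For each first order sentence with parameters from $a$,
there is a code in $N$, of size at most $|a|$ in $N$, which in every
outer universe holds of $(X,H)$ exactly when the sentence holds in
$L_\eta(a)[X,H]$.
\item[(2)] If $N$ is countable, then a code $\theta\in N$ is satisfied
by some pair if and only if $N$ thinks that this is so after collapsing
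$\theta$ to be countable.
\end{itemize}
\end{fact}

The structure $L_\eta(a)[X,H]$ in (1) contains $L_\gamma[X]$. It can
evaluate the names in $a$ by filters in $L_\gamma[X]$, and it can
compute the truth values of the resulting codes. So any statement
obtained from these operations by quantifying over $a$ and
$L_\gamma[X]$ has a code of size at most $|a|$. This is how (1) will be
used.

In $L$, let $\p$ be the Easton support iteration that forces at each
inaccessible $\delta\leq\gamma$ with the Cohen poset
$\q_\delta=\delta^{<\delta}$ of the extension so far. We write
$\p_{<\beta}$ and $\p_{\leq\beta}$ for its initial segments, regard
each as a subset of the later ones, and pass to separative quotients
without comment.

\begin{definition}
A \emph{partial generic} of \emph{height} $\beta<\gamma$ is an
$L$-generic filter $g$ on $\p_{\leq\beta}$. If $\beta$ is inaccessible
in $L$, then $g(\beta):\beta\to\beta$ denotes the function added at the
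last stage.
\end{definition}

All dense subsets of $\p_{\leq\beta}$ in $L$ belong to $L_\gamma$, so
genericity over $L_\gamma$ is the same thing. For the next fact, see
\cite{Cummings}.

\begin{fact}\label{f:easton}
The iteration $\p$ preserves cofinalities and {\rm GCH}. Moreover:
\begin{itemize}
\item[(1)] If $\delta\leq\gamma$ is Mahlo in $L$, then
$\p_{<\delta}\subseteq L_\delta$ is the union of its initial segments
and is $\delta$-cc. Hence a filter on it is generic as soon as its
restrictions are.
\item[(2)] Let $g$ be a partial generic of height $\beta<\beta'\leq\gamma$,
and let $\delta$ be the least $L$-inaccessible above $\beta$. In
$L[g]$, any intersection of fewer than $\delta$ dense open subsets of
the quotient $\p_{\leq\beta'}/g$ is dense.
\end{itemize}
\end{fact}

Statements (1) and (2) also hold for the product of two copies of $\p$.
For (1), the usual proof shows that $\p_{<\delta}$ is $\delta$-Knaster.
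For (2), $\p_{\leq\beta'}$ is a projection of the product of
$\p_{\leq\beta}$ with a ${<}\delta$-closed term forcing, and Easton's
lemma applies.

\section{Generic filters from $0^\#$}\label{sec:generics}
In this section, we show that $V$ has an ample supply of partial
generics. The method is standard (see \cite{BJW} and \cite{Fr00}), but
we need the freedom to extend an arbitrary partial generic, so we give
the proofs. From now on, $0^\#$ exists, and \emph{indiscernible} means
Silver indiscernible. The indiscernibles are Mahlo in $L$, and they are
club in $\gamma$.

\begin{lemma}\label{le:limit}
Suppose $J\subseteq\gamma$ is a nonempty set of indiscernibles with no
largest element, and $\delta=\sup J$. Suppose that
$\la g_\iota\mid\iota\in J\ra$ is an increasing sequence of partial
generics, that $g_\iota$ has height $\iota$, and that the functions
$g_\iota(\iota)$ end-extend one another. Then $g=\bigcup_\iota g_\iota$
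is $L$-generic for $\p_{<\delta}$, and
$c=\bigcup_\iota g_\iota(\iota)$ is $L[g]$-generic for $\q_\delta$.
\end{lemma}
\begin{proof}
The first assertion follows from Fact \ref{f:easton}(1). Let $\dot E$
be a name forced to be a dense subset of $\q_\delta$. It is definable
in $L$ from finitely many indiscernibles. Choose $\iota\in J$ above
those among them that are less than $\delta$. By shifting
indiscernibles, we obtain an elementary $j:L\to L$ with critical point
$\iota$ such that $j(\iota)=\delta$ and $\dot E=j(\dot E_0)$ for some
$\dot E_0$. Since $j$ is the identity on $\p_{<\iota}$, it lifts to an
embedding of $L[g\cap\p_{<\iota}]$ into $L[g]$. The value of $\dot E_0$
is dense in $\q_\iota$, so it contains an initial segment of
$g_\iota(\iota)$. This initial segment of $c$ is fixed by $j$, and
hence belongs to the value of $\dot E$.
\end{proof}

\begin{lemma}\label{le:extend}
Suppose $g\in V$ is a partial generic of height $\beta$, that
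$\beta\leq\beta'<\gamma$, and that $p\in\p_{\leq\beta'}/g$. Then there
is a partial generic $g'\in V$ of height $\beta'$ with $g\subseteq g'$
and $p\in g'$.
\end{lemma}
\begin{proof}
By increasing $\beta'$ and restricting afterwards, we may assume that
$\beta'$ is an indiscernible above $\beta$. We argue by induction on
$\beta'$.

Suppose first that no indiscernible lies strictly between $\beta$ and
$\beta'$. Let $\kappa_1<\kappa_2<\cdots$ be the next indiscernibles
after $\beta'$. Every dense open subset of $\p_{\leq\beta'}/g$ in
$L[g]$ has a name in $L_{\kappa_1}$. This name has the form
$\tau(\vec\xi,\beta',\kappa_1,\ldots,\kappa_n)$ for a Skolem term
$\tau$ and ordinals $\vec\xi\leq\beta$. For a fixed $\tau$, these names
form a set in $L$ of size at most $\max(|\beta|^L,\omega)$. By Fact
\ref{f:easton}(2), we can meet all the corresponding dense open sets in
one step. There are countably many terms, so a descending
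$\omega$-sequence below $p$ generates the required filter.

If $\beta'$ has an immediate predecessor $\iota>\beta$ among the
indiscernibles, we extend $g$ to height $\iota$ by the inductive
hypothesis and then use the first case.

Finally, suppose $\beta'$ is a limit of indiscernibles. By Fact
\ref{f:easton}(1), there is an indiscernible $\iota$ between $\beta$
and $\beta'$ such that $p\restrict\beta'\in\p_{<\iota}$ and $p(\beta')$
is equivalent to a $\p_{<\iota}$-name for an element of $\q_\iota$. By
the inductive hypothesis, $g$ extends to some $g_\iota$ of height
$\iota$ which contains $p\restrict\beta'$ and for which
$g_\iota(\iota)$ extends the value of this name. Now proceed through
the indiscernibles in $(\iota,\beta']$. At successor steps, use the
first case to make the last function extend the previous one. At limit
steps, use Lemma \ref{le:limit}. The filter obtained at $\beta'$
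contains $p$.
\end{proof}

\begin{lemma}\label{le:avoid}
For every $z\in V_\gamma\setminus L$ and $\beta<\gamma$, there is a
partial generic $g\in V$ of height $\beta$ with $z\notin L[g]$.
\end{lemma}
\begin{proof}
The two proofs above use only statements (1) and (2) of Fact
\ref{f:easton}. They apply equally to the product of two copies of
$\p$, with a pair of functions at each last stage. So $V$ contains
mutually generic filters $g^0$ and $g^1$ on $\p_{\leq\beta}$. Since
$L[g^0]\cap L[g^1]=L$, one of them is as required.
\end{proof}

\section{Adding a theory}\label{sec:theory}
In this section, we define a forcing $\R$ that adds a theory, and the
class forcing $\B$ determined by that theory. We then prove that any
model of a condition in $\R$ can be extended to meet any given dense
subclass of $\B$.

Working in $L$, choose an indiscernible $\iota>\gamma$ and an
elementary submodel of $L_\iota$ of size $\gamma$ that contains
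$\gamma+1$ as a subset and is closed under ${<}\gamma$-sequences. Let
$N$ be its transitive collapse. Then $N$ is a level of $L$ satisfying
ZFC, it has size $\gamma$ in $L$, and it is closed under
${<}\gamma$-sequences in $L$. Let
\[
\mu_k=(\gamma^{+k})^N\quad\text{and}\quad\lambda=\sup_{k<\omega}\mu_k.
\]
If $g$ is a partial generic, then $N[g]$ has the same cardinals as $N$
and satisfies GCH. Sizes of codes will be computed in these models.

Fix a generic extension $W$ of $V$ in which $\gamma$, and hence $N$, is
countable. Within this section, all sets and generic filters are taken
from $W$.

\begin{definition}\label{d:point}
A set $X\subseteq\gamma$ is \emph{rich} if Lemma \ref{le:extend} holds
with $L_\gamma[X]$ in place of $V$. Let $g$ be a partial generic. A
\emph{$g$-point} is a pair $(X,H)$ of subsets of $\gamma$ such that $X$
is rich and $g,H\in L_\gamma[X]$. A code in $N[g]$ is
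\emph{$g$-consistent} if some $g$-point satisfies it.
\end{definition}

If $(X,H)$ is a $g$-point, then so is $(X,H')$ for any
$H'\subseteq\gamma$ in $L_\gamma[X]$. By Fact \ref{f:codes}(1), the
property of being a $g$-point has a code in $N[g]$. By Fact
\ref{f:codes}(2), $g$-consistency is therefore definable in $N[g]$ from
$g$, uniformly. The next lemma shows that it is unaffected when $g$
grows.

\begin{lemma}\label{le:absolute}
Suppose $g\subseteq g'$ are partial generics and
$\theta,\theta_1,\theta_2\in N[g]$ are codes.
\begin{itemize}
\item[(1)] The code $\theta$ is $g$-consistent if and only if it is
$g'$-consistent.
\item[(2)] Let $\alpha<\gamma$ and $k<\omega$. Suppose $\theta_1$ and
$\theta_2$ are $g$-consistent with the same $\alpha$-codes of size at
most $\mu_k$ in $N[g]$. Then they are $g'$-consistent with the same
$\alpha$-codes of size at most $\mu_k$ in $N[g']$.
\end{itemize}
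\end{lemma}
\begin{proof}
Let $\beta'$ be the height of $g'$. We view $N[g']$ as an extension of
$N[g]$ by $\p_{\leq\beta'}/g$.

(1) Every $g'$-point is a $g$-point. For the converse, let a $g$-point
$(X,H)$ satisfy $\theta$, and suppose that some $p\in g'$ forces that
$\theta$ is not consistent relative to the generic filter. Since $X$ is
rich, $L_\gamma[X]$ contains a partial generic $g''\supseteq g$ of
height $\beta'$ with $p\in g''$. Then $(X,H)$ is a $g''$-point
satisfying $\theta$, which is a contradiction.

(2) Suppose that $\chi\in N[g']$ is an $\alpha$-code of size at most
$\mu_k$ such that $\theta_1\wedge\chi$ is $g'$-consistent and
$\theta_2\wedge\chi$ is not. Choose a name $\dot\chi\in N[g]$ for
$\chi$ of hereditary size at most $\mu_k$, and $p\in g'$ forcing all of
this. By Fact \ref{f:codes}(1), there is an $\alpha$-code
$\chi^*\in N[g]$ of size at most $\mu_k$ which says:
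\begin{quote}
there is a partial generic $g''\in L_\gamma[X]$ of height $\beta'$ such
that $g\subseteq g''$, $p\in g''$ and $(X,H)\models\dot\chi^{g''}$.
\end{quote}
A $g'$-point satisfying $\theta_1\wedge\chi$ is a $g$-point satisfying
$\theta_1\wedge\chi^*$. So some $g$-point satisfies
$\theta_2\wedge\chi^*$. If $g''$ witnesses $\chi^*$ for this point,
then it is a $g''$-point satisfying $\theta_2\wedge\dot\chi^{g''}$.
This contradicts the choice of $p$.
\end{proof}

Suppose that $G\subseteq\p_{<\gamma}$ is $N$-generic. Let
$G_\beta=G\cap\p_{\leq\beta}$, and let
\[
M=V_\gamma^{N[G]}=V_\gamma^{L[G]}=\bigcup_{\beta<\gamma}L_\gamma[G_\beta].
\]
By a \emph{code over $G$} we mean a code of size at most $\lambda$ that
belongs to $N[G_\beta]$ for some $\beta<\gamma$. We call it
\emph{consistent} if it is $G_\beta$-consistent. By Lemma
\ref{le:absolute}(1), the choice of $\beta$ does not matter. We write
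$\theta\vdash\chi$ if $\theta\wedge\neg\chi$ is not consistent. This
means that every $G_\beta$-point satisfying $\theta$ satisfies $\chi$,
where $\beta$ is any ordinal with $\theta,\chi\in N[G_\beta]$.

\begin{definition}
The conditions of $\R\in N[G]$ are the pairs $(\alpha,\theta)$, where
$\alpha<\gamma$ and $\theta$ is a consistent $\alpha$-code over $G$. We
let $(\alpha',\theta')\leq(\alpha,\theta)$ if
\[
\alpha\leq\alpha',\qquad\theta'\vdash\theta\qquad\text{and}\qquad
\theta\vdash\theta'\restrict\alpha.
\]
\end{definition}

The last clause says that a model of $\theta$ becomes a model of
$\theta'$ when all the new variables $h_\xi$ are made false. The order
is clearly transitive. Whether $r\in N[G_\beta]$ is a condition, and
whether it extends another condition in $N[G_\beta]$, depends only on
$G_\beta$. So we may speak of conditions in $N[g]$ for a partial
generic $g$. We record two consequences of the definition.
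\begin{itemize}
\item[(R1)] If $(\alpha',\theta')\leq(\alpha,\theta)$, then $\theta$
and $\theta'$ are consistent with the same $\alpha$-codes.
\item[(R2)] A descending sequence $\la(\alpha_i,\theta_i)\mid i<\eta\ra$
in $N[G_\beta]$, with $0<\eta<\gamma$, has the lower bound
$(\sup_i\alpha_i,\bigwedge_i\theta_i)$.
\end{itemize}
For (R1), replace a witness $(X,H)$ by $(X,H\cap\alpha)$. For (R2),
observe that $\theta_i\vdash\theta_j\restrict\alpha_i$ for all $i$ and
$j$.

\begin{definition}\label{d:B}
Suppose $F\subseteq\R$ is $N[G]$-generic. Let $T$ be the set of codes
$\varphi\in M$ such that, for some $(\alpha,\theta)\in F$, the code
$\varphi$ is an $\alpha$-code consistent with $\theta$. Let $\B$ be $T$
with the preorder
\[
\varphi\leq\psi\quad\text{if and only if}\quad\varphi\wedge\neg\psi\notin T.
\]
\end{definition}

Every code in $M$ is an $\alpha$-code for some $\alpha<\gamma$. By
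(R1), any $(\alpha,\theta)\in F$ determines which $\alpha$-codes belong
to $T$. Our ground model will be $\la M,\in,G,T\ra$. It does not have a
predicate for $F$.

\begin{lemma}\label{le:forcingthm}
The structure $\la M,\in,G,T\ra$ is a ground model, and $\B$ satisfies
the forcing theorem over it.
\end{lemma}
\begin{proof}
The forcing $\R$ adds no sequences of ordinals of length less than
$\gamma$ to $N[G]$. Indeed, $\p_{<\gamma}$ is $\gamma$-cc, so any
${<}\gamma$-sequence of conditions in $N[G]$ lies in some $N[G_\beta]$,
and (R2) applies. So $\gamma$ is inaccessible in $N[G][F]$ and
$M=V_\gamma^{N[G][F]}$, which gives the first assertion.

A disjunction in $M$ belongs to $T$ exactly when one of its disjuncts
does. So $\B$, modulo equivalence, consists of the nonzero elements of
a Boolean algebra in which every set in $M$ has a supremum, given by
its disjunction. The usual recursion for Boolean values now assigns to
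each atomic statement about names a code in $M$, and the statement
holds in an extension exactly when this code is in the generic filter.
The forcing theorem follows by induction on formulas (see
\cite{HKLNS}).
\end{proof}

Next, we measure how much a formula about $T$ can detect about a
condition.

\begin{definition}
We write $(\alpha,\theta_1)\equiv_k(\alpha,\theta_2)$ if $\theta_1$ and
$\theta_2$ are consistent with the same $\alpha$-codes over $G$ of size
at most $\mu_k$.
\end{definition}

\begin{lemma}[Retagging Lemma]\label{le:retag}
Suppose $(\alpha,\theta_1)\equiv_{k+1}(\alpha,\theta_2)$ and
$(\alpha',\theta')\leq(\alpha,\theta_1)$. Then there is an
$\alpha'$-code $\zeta$ over $G$, of size at most $\mu_{k+1}$, such that
\[
\theta'\vdash\zeta,\qquad
(\alpha',\theta_2\wedge\zeta)\leq(\alpha,\theta_2)\qquad\text{and}\qquad
(\alpha',\theta_2\wedge\zeta)\equiv_k(\alpha',\theta').
\]
\end{lemma}
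\begin{proof}
Choose $\beta$ with $\theta'\in N[G_\beta]$. Let $\zeta$ be the
conjunction of all $\neg\chi$, where $\chi\in N[G_\beta]$ is an
$\alpha'$-code of size at most $\mu_k$ that is inconsistent with
$\theta'$. By GCH, $\zeta$ has size at most $\mu_{k+1}$. Clearly
$\theta'\vdash\zeta$, and the two codes are consistent with the same
$\alpha'$-codes of size at most $\mu_k$ in $N[G_\beta]$. By Lemma
\ref{le:absolute}(2), we have $(\alpha',\zeta)\equiv_k(\alpha',\theta')$.

Now $\theta_1\vdash\theta'\restrict\alpha\vdash\zeta\restrict\alpha$.
Since $\zeta\restrict\alpha$ is an $\alpha$-code of size at most
$\mu_{k+1}$, it follows that $\theta_2\vdash\zeta\restrict\alpha$. So
$(\alpha',\theta_2\wedge\zeta)$ is a condition extending
$(\alpha,\theta_2)$.

Let $\chi$ be an $\alpha'$-code over $G$ of size at most $\mu_k$. If
$\chi$ is consistent with $\theta_2\wedge\zeta$, then it is consistent
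with $\zeta$, and hence with $\theta'$. Conversely, suppose $\chi$ is
consistent with $\theta'$. By Fact \ref{f:codes}(1), there is an
$\alpha$-code $\pi$ of size at most $\mu_{k+1}$ which says:
\begin{quote}
there is $H'\subseteq\alpha'$ in $L_\gamma[X]$ such that
$H'\cap\alpha=H\cap\alpha$ and $(X,H')\models\chi\wedge\zeta$.
\end{quote}
A point satisfying $\theta'\wedge\chi$ satisfies $\theta_1\wedge\pi$.
So some point $(X,H)$ satisfies $\theta_2\wedge\pi$. If $H'$ witnesses
$\pi$ for this point, then $(X,H')$ satisfies
$\theta_2\wedge\zeta\wedge\chi$.
\end{proof}

Let $\sigma$ be a sentence in the language of $\la M,\in,G,T\ra$ with
parameters from $M$. We define the relation $r\forces\sigma$ in $N[G]$,
for $r=(\alpha,\theta)\in\R$, by the following recursion.
\begin{itemize}
\item[(1)] An atomic sentence not mentioning $T$ is forced if it is
true.
\item[(2)] $r\forces\varphi\in T$ if $\varphi$ is an $\alpha$-code
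consistent with $\theta$.
\item[(3)] A disjunction is forced if one of its disjuncts is. An
existential sentence is forced if one of its instances with a parameter
from $M$ is.
\item[(4)] $r\forces\neg\sigma$ if no extension of $r$ forces $\sigma$.
\end{itemize}
This relation passes to extensions of $r$. By the usual induction,
$\sigma$ holds in $\la M,\in,G,T\ra$ if and only if some condition in
$F$ forces it.

\begin{lemma}\label{le:invariant}
Suppose that negations are nested at most $k$ deep in $\sigma$ and
$r_1\equiv_k r_2$. Then $r_1\forces\sigma$ if and only if
$r_2\forces\sigma$.
\end{lemma}
\begin{proof}
We argue by induction on $\sigma$. The atomic case holds because the
codes in $M$ have size less than $\mu_0$, and the cases in (3) are
immediate. Suppose the claim holds for $\sigma$ and $k$, and that
$r_1\equiv_{k+1}r_2$. If an extension of $r_1$ forces $\sigma$, then
Lemma \ref{le:retag} gives an $\equiv_k$-equivalent extension of $r_2$,
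which also forces $\sigma$. By symmetry, $r_1$ and $r_2$ agree about
$\neg\sigma$.
\end{proof}

We can now prove the key property of $\R$. Note that the point $(X,H)$
in the next lemma is not assumed to be generic in any sense.

\begin{lemma}[Capturing Lemma]\label{le:capture}
Let $g$ be a partial generic, $r=(\alpha,\theta)\in N[g]$ a condition,
$a\in L_\gamma[g]$, and $\sigma(v,w)$ a formula. Suppose that for every
$N$-generic $G*F$ with $g\subseteq G$ and $r\in F$, the formula
$\sigma(v,a)$ defines over $\la M,\in,G,T\ra$ a dense subclass of $\B$.

Let $(X,H)$ be a $g$-point satisfying $\theta$, with
$H\subseteq\alpha$. Then there are a partial generic $g'\supseteq g$ in
$L_\gamma[X]$, a condition $r'=(\alpha',\theta')\leq r$ in $N[g']$, an
$\alpha'$-code $\varphi\in L_\gamma[g']$, and a set
$H'\subseteq\alpha'$ in $L_\gamma[X]$ such that:
\begin{itemize}
\item[(1)] $H'\cap\alpha=H$ and $(X,H')\models\theta'\wedge\varphi$,
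\item[(2)] $r'\forces\sigma(\varphi,a)$ in $N[G]$ for every $N$-generic
$G\supseteq g'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $k$ bound the nesting of negations in $\sigma$. In $N[g]$, let $Z$
be the set of tuples $(\beta',p,\alpha',\dot\zeta,\dot\varphi)$ with
the following properties. The ordinals $\beta'$ and $\alpha'$ are less
than $\gamma$, with $\beta'$ at least the height of $g$, and
$p\in\p_{\leq\beta'}/g$. The sets $\dot\zeta$ and $\dot\varphi$ are
$(\p_{\leq\beta'}/g)$-names of hereditary size at most $\mu_{k+1}$.
Finally, $p$ forces in $\p_{<\gamma}/g$ that $\dot\zeta$ and
$\dot\varphi$ are $\alpha'$-codes, that $\dot\varphi\in M$, and that
\[
(\alpha',\theta\wedge\dot\zeta)\leq r\qquad\text{and}\qquad
(\alpha',\theta\wedge\dot\zeta)\forces\sigma(\dot\varphi,a).
\]
The set $Z$ has hereditary size at most $\mu_{k+2}$. By Fact
\ref{f:codes}(1), there is an $\alpha$-code $\upsilon\in N[g]$ of size
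at most $\mu_{k+2}$ which says of a pair $(Y,I)$:
\begin{quote}
for some $(\beta',p,\alpha',\dot\zeta,\dot\varphi)\in Z$, there are in
$L_\gamma[Y]$ a partial generic $g'\supseteq g$ of height $\beta'$ with
$p\in g'$, and a set $I'\subseteq\alpha'$ with
$I'\cap\alpha=I\cap\alpha$, such that
$(Y,I')\models\dot\zeta^{g'}\wedge\dot\varphi^{g'}$.
\end{quote}
It suffices to show that $\theta\vdash\upsilon$. For then $(X,H)$
satisfies $\upsilon$, and the witnesses give the conclusion with
$\theta'=\theta\wedge\dot\zeta^{g'}$ and $\varphi=\dot\varphi^{g'}$.

Suppose instead that $\theta\wedge\neg\upsilon$ is consistent. Let
\[
r_1=\bigl(\alpha+1,\ \theta\wedge(h_\alpha\rightarrow\neg\upsilon)\bigr).
\]
This is a condition extending $r$, since the new axiom holds when
$h_\alpha$ is false. Its code is consistent with $h_\alpha$, since
$\theta$ and $\upsilon$ do not mention $h_\alpha$. Choose an
$N$-generic $G*F$ with $g\subseteq G$ and $r_1\in F$. Then
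$h_\alpha\in T$. By density, there is $\varphi\in T$ such that
$\varphi\leq h_\alpha$ and $\sigma(\varphi,a)$ holds. Choose
$(\alpha',\theta')\leq r_1$ in $F$ which forces $\sigma(\varphi,a)$,
with $\alpha'$ so large that $\varphi$ is an $\alpha'$-code.

Apply Lemma \ref{le:retag} with $\theta_1=\theta_2=\theta$. We obtain
an $\alpha'$-code $\zeta$ of size at most $\mu_{k+1}$ such that
$\theta'\vdash\zeta$ and $(\alpha',\theta\wedge\zeta)$ is an extension
of $r$ which is $\equiv_k$-equivalent to $(\alpha',\theta')$. By Lemma
\ref{le:invariant}, this extension forces $\sigma(\varphi,a)$. Some
$p\in G$ forces these facts about suitable names for $\zeta$ and
$\varphi$. Hence, for a large enough $\beta'$, there is a tuple
$(\beta',p,\alpha',\dot\zeta,\dot\varphi)\in Z$ such that
$p\in G_{\beta'}$ and the two names evaluate to $\zeta$ and $\varphi$.
We may also assume that $\theta'\in N[G_{\beta'}]$.

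Since $\varphi\in T$, there is a $G_{\beta'}$-point $(Y,I)$ satisfying
$\theta'\wedge\varphi$, and we may take $I\subseteq\alpha'$. It
satisfies $\zeta\wedge\varphi$, and $G_{\beta'}\in L_\gamma[Y]$. So it
satisfies $\upsilon$, as witnessed by our tuple, $G_{\beta'}$ and $I$
itself. On the other hand, $\varphi\leq h_\alpha$ means that
$\theta'\wedge\varphi\vdash h_\alpha$, so $\alpha\in I$. Since
$(\alpha',\theta')\leq r_1$, the point satisfies $\neg\upsilon$. This
is a contradiction.
\end{proof}

\section{Creating $0^\#$}\label{sec:main}
In this section, we construct $G$ and $F$ inside $V$, together with a
generic filter for $\B$ that recovers all of $V_\gamma$.

The construction will choose a descending sequence of conditions in
$\R$ by consulting $V_\gamma$. To pass a limit stage, we need the
sequence chosen so far to lie in some $N[g]$. We arrange this by
recording the choices in the Cohen functions $g(\delta)$, as follows.

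Fix in $L$ a list $\la\dot r_\xi\mid\xi<\gamma\ra$ of elements of $N$
such that $\dot r_\xi$ is a $\p_{\leq\xi}$-name, and every
$\p_{\leq\beta}$-name in $N$ with $\beta<\gamma$ occurs unboundedly
often. This is possible because $N$ has size $\gamma$ in $L$. The
proper initial segments of the list belong to $N$. Let $g$ be a partial
generic of height $\beta$, and let $c\in L_\gamma[g]$ be a sequence of
ordinals ${\leq}\beta$. We define a condition $r(c)$ by a recursion in
$N[g]$.
\begin{itemize}
\item[(1)] $r(\emptyset)=(0,\top)$, where $\top$ is the empty
conjunction.
\item[(2)] $r(c^\frown\xi)$ is the value of $\dot r_\xi$ if this value
is a condition extending $r(c)$, and it is $r(c)$ otherwise.
\item[(3)] If $c$ has limit length, then $r(c)$ is the lower bound
given by (R2) of the conditions assigned to its proper initial
segments.
\end{itemize}
The result does not change when $g$ is extended. For $L$-generic
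$G\subseteq\p_{<\gamma}$, we thus obtain an order preserving map
$c\mapsto r(c)$ from $\q_\gamma$ to $\R$ in $L[G]$. Every extension of
$r(c)$ has the form $r(c^\frown\xi)$. It follows that if
$c:\gamma\to\gamma$ is $L[G]$-generic for $\q_\gamma$, then the
conditions $r(c\restrict\eta)$ generate an $N[G]$-generic filter on
$\R$.

\begin{theorem}\label{th:main}
Suppose that $0^\#$ exists and $\gamma$ is inaccessible. Let
$z\in V_\gamma\setminus L$, and let $\Theta$ be a recursive set of
sentences true in $\la V_\gamma,\in\ra$. Then $V$ contains a ground
model $\la M,\in,A\ra$, a tame class forcing over it, and a generic
filter $K$ such that:
\begin{itemize}
\item[(1)] $M=V_\gamma^{L[G]}$ for an $L$-generic
$G\subseteq\p_{<\gamma}$. In particular, $M$ has the cofinalities of
$L_\gamma$ and satisfies {\rm GCH} and ``$0^\#$ does not exist''.
\item[(2)] $z\notin M$.
\item[(3)] $M[K]=V_\gamma$.
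\item[(4)] Every condition forces $\Theta$ and ``$0^\#$ exists''.
\end{itemize}
\end{theorem}
\begin{proof}
Fix $X\subseteq\gamma$ in $V$ with $L_\gamma[X]=V_\gamma$. By Lemma
\ref{le:extend}, $X$ is rich. So $(X,H)$ is a $g$-point whenever
$g\in V$ is a partial generic and $H\in V$ is a bounded subset of
$\gamma$. List in order type $\gamma$, each one unboundedly often, all
pairs $(\sigma,\dot a)$ where $\sigma(v,w)$ is a formula and
$\dot a\in L_\gamma$ is a $\p_{\leq\beta}$-name for some
$\beta<\gamma$.

\emph{The construction.} Working in $V$, we build increasing sequences
of indiscernibles $\delta_i<\gamma$, partial generics $g_i$ of height
$\delta_i$, and sets $H_i$, for $i<\gamma$. Write $c_i=g_i(\delta_i)$
and $r(c_i)=(\alpha_i,\theta_i)$. We maintain that:
\begin{itemize}
\item[(a)] $c_j$ end-extends $c_i$ for $i<j$,
\item[(b)] $H_i\subseteq\alpha_i$, and $H_j\cap\alpha_i=H_i$ for $i<j$,
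\item[(c)] $(X,H_i)\models\theta_i$.
\end{itemize}

To begin, choose $\delta_0$ above the rank of $z$. By Lemma
\ref{le:avoid}, choose $g_0$ with $z\notin L[g_0]$. Let
$H_0=\emptyset$. Clause (c) holds because $r(c_0)\leq(0,\top)$.

Suppose stage $i$ is complete, and let $(\sigma,\dot a)$ be the $i$th
pair on the list. Suppose that $\dot a$ is a $\p_{\leq\delta_i}$-name
and that the hypothesis of Lemma \ref{le:capture} holds for $g_i$,
$r(c_i)$, $\dot a^{g_i}$ and $\sigma$. (This hypothesis is a statement
about forcing in $N[g_i]$, so it can be tested in $V$.) Apply the lemma
to the point $(X,H_i)$, obtaining $g'$, $r'$, $\varphi$ and $H'$. These
objects are in $V$, because $L_\gamma[X]=V_\gamma$. If the supposition
fails, let $g'=g_i$, $r'=r(c_i)$ and $H'=H_i$.

In either case, choose $\xi$ above the height of $g'$ such that
$\dot r_\xi$ is a name from the forcing that added $g'$ and has value
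$r'$. Let $\delta_{i+1}<\gamma$ be an indiscernible above $\xi$. By
Lemma \ref{le:extend}, there is $g_{i+1}\supseteq g'$ of height
$\delta_{i+1}$ such that $c_{i+1}$ extends $c_i{}^\frown\xi$. Then
$r(c_{i+1})\leq r'$. Let $H_{i+1}=H'$. Clause (c) holds because
$(X,H')$ satisfies the code of $r'$, and making the new variables false
preserves satisfaction along the order of $\R$.

At a limit $i<\gamma$, let $\delta_i=\sup_{j<i}\delta_j$. By Lemma
\ref{le:limit}, the unions of the $g_j$ and of the $c_j$ together form
a partial generic $g_i$ of height $\delta_i$. Let
$H_i=\bigcup_{j<i}H_j$. By (b) and (c) at earlier stages, $(X,H_i)$
satisfies each $\theta_j$ with $j<i$. Every conjunct of $\theta_i$
follows from some such $\theta_j$, so (c) holds.

Let $G$, $c$ and $H$ be the unions of the $g_i$, the $c_i$ and the
$H_i$. By Lemma \ref{le:limit}, $G*c$ is $L$-generic for
$\p_{\leq\gamma}$. So the conditions $r(c_i)$ generate an
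$N[G]$-generic filter $F\subseteq\R$. Define $M$, $T$ and $\B$ from $G$
and $F$, and let $A=(G,T)$. Statement (1) holds by Fact \ref{f:easton}
and because set forcing over $L$ does not add $0^\#$. By Fact
\ref{f:easton}(2), the elements of $M$ of rank less than $\delta_0$
belong to $L[g_0]$. This gives (2).

\emph{The generic filter.} Let
\[
K=\{\varphi\in M\mid\varphi\text{ is a code and }(X,H)\models\varphi\}.
\]
If $\varphi\in K$ is an $\alpha_i$-code, then $(X,H_i)$ is a point
satisfying $\theta_i\wedge\varphi$, and so $\varphi\in T$. Hence
$K\subseteq\B$. If $\varphi\in K$ and $\varphi\leq\psi$, then
$\varphi\wedge\neg\psi$ is not in $T$, hence not in $K$, and so
$\psi\in K$. Since $K$ is closed under finite conjunctions, it is a
filter.

Suppose $D\subseteq\B$ is dense and defined over $\la M,\in,G,T\ra$ by
$\sigma(v,a)$. Fix a name $\dot a$ for $a$ from our list. Some
condition in $G*F$ forces over $N$ that $\sigma(v,\dot a)$ defines a
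dense subclass of $\B$. So the hypothesis of Lemma \ref{le:capture}
holds at every sufficiently late stage at which $(\sigma,\dot a)$ is
considered. Take such a stage, and let $r'=(\alpha',\theta')$,
$\varphi$ and $H'$ be as obtained there. Then $r'\in F$ and $r'$ forces
$\sigma(\varphi,a)$, so $\varphi\in D$. Also $H\cap\alpha'=H'$, so
$\varphi\in K$. Therefore $K$ is generic.

The value of a name in $M$ is computed from the name and a bounded part
of $K$, so $M[K]\subseteq V_\gamma$. Conversely, every element of
$L_\gamma[X]$ is denoted by a term of the ramified language for
$L_\eta[X\cap\eta]$, for some $\eta<\gamma$. Sentences of this language
translate into codes in $L_\gamma$, and hence its terms translate into
$\B$-names. So $M[K]\supseteq L_\gamma[X]=V_\gamma$. This proves (3).

\emph{Tameness.} By Lemma \ref{le:forcingthm}, $\B$ satisfies the
forcing theorem. Let $\la\sigma_n\mid n<\omega\ra$ be a recursive list
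of the axioms of ZFC in the forcing language, the members of $\Theta$,
and the sentence ``$0^\#$ exists''. Since $\gamma$ is inaccessible in
$V$, all of these hold in $\la V_\gamma,\in,M,G,T,K\ra$. So each
$\sigma_n$ is forced by some $\varphi_n\in K$. Choose $\beta<\gamma$
above the ranks of all the $\varphi_n$. Let $\psi_n$ be the disjunction
of all conditions of $\B$ of rank less than $\beta$ that force
$\sigma_n$. Then $\psi_n\in K$. Every extension of $\psi_n$ is
compatible with one of its disjuncts, so $\psi_n$ forces $\sigma_n$.

The structure $\la M,\in,G,T\ra$ is a set in $L[G][c]$, so the sequence
$\la\psi_n\mid n<\omega\ra$ can be defined there. It has rank less than
$\gamma$, and hence it belongs to $M$. Thus $\psi=\bigwedge_n\psi_n$ is
a condition in $K$ that forces every $\sigma_n$. The restriction of
$\B$ to the conditions below $\psi$ is the required forcing, and the
corresponding part of $K$ is the required filter.
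\end{proof}

The ground model has a definable global well-ordering, obtained from
$G$. So its definable classes make it a model of G\"odel--Bernays set
theory with global choice, GBC. We conclude that no large cardinal
axiom is beyond the reach of class forcing from below $0^\#$.

\begin{corollary}
Suppose $\gamma$ is inaccessible and $V_\gamma$ satisfies a sentence
$\Phi$ together with ``$0^\#$ exists''. Then there is a transitive
model of {\rm GBC} in which $0^\#$ does not exist, and in which some
tame class forcing forces $\Phi$ and adds $0^\#$.
\end{corollary}

For example, $\Phi$ may assert that there is a proper class of
$\omega_1$-iterable, Ramsey, measurable or supercompact cardinals. By
\cite{GW}, the ground model does not even have an inner model with an
$\omega_1$-iterable cardinal.

Every model of which $V_\gamma$ is a set generic extension contains
$0^\#$. For class forcing, nothing beyond $L$ is common to all grounds.

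\begin{corollary}
If $0^\#$ exists and $\gamma$ is inaccessible, then the intersection of
the class grounds of $V_\gamma$ is $L_\gamma$.
\end{corollary}
\begin{proof}
Every class ground contains $L_\gamma$. By Theorem \ref{th:main}, each
element of $V_\gamma\setminus L$ is omitted by some class ground.
\end{proof}

Finally, we turn to Friedman's question. The hypothesis below holds if
there is an $\omega_1$-iterable cardinal, since the argument of
\cite{GW} that such a cardinal yields $0^\#$ relativizes to any real.

\begin{corollary}
If $0^{\#\#}$ exists, then $L[0^\#]$ is a tame class generic extension
of a ground model $\la M,\in,A\ra$, where $M$ is an inner model that
does not contain $0^\#$.
\end{corollary}
\begin{proof}
Let $\kappa$ be a Silver indiscernible for $L[0^\#]$. In $L[0^\#]$, the
cardinal $\kappa$ is inaccessible and $V_\kappa=L_\kappa[0^\#]$. Apply
Theorem \ref{th:main} there, and let $M_\kappa$, $A_\kappa$,
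$\B_\kappa$ and $K_\kappa$ be the least witnesses in the canonical
well-ordering, where $\B_\kappa$ is the ordered forcing. If
$\kappa<\kappa'$ are two such indiscernibles, then some elementary
embedding of $L[0^\#]$ into itself has critical point $\kappa$ and
sends $\kappa$ to $\kappa'$. So the structures
\[
\la L_\kappa[0^\#],\in,M_\kappa,A_\kappa,\B_\kappa,K_\kappa\ra
\]
form an elementary chain. The axioms for the ground model, the
definability and tameness of the forcing, the genericity of the filter,
and the assertion that every set is the value of a name are all
expressed by first order sentences. Hence they hold in the union of the
chain, whose universe is $L[0^\#]$.
\end{proof}

Our construction uses an inaccessible cardinal in order to evaluate
codes of arbitrary complexity in a single recursion. It also uses the
predicate $A$, as the usual notion of a ground model allows. We do not
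know whether either can be removed.

\begin{question}
Can the ground model in Theorem \ref{th:main} be chosen to be first
order definable in the extension? Does the consistency of $0^\#$ alone
imply that it is consistent for tame forcing to add it?
\end{question}

\begin{question}
Is there a model of ZFC without $0^\#$ over which a tame class forcing,
definable with no additional predicate, adds $0^\#$?
\end{question}

\end{document}
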